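\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\def\zz{{\bf Z}}
\def\ff{{\bf F}}
\def\qq{{\bf Q}}
\def\rr{{\bf R}}
\def\cc{{\bf C}}
\def\calg{\mathcal{G}}
\def\co{\colon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Universality and undecidability of geography]{Universality and Undecidability in the Geography Problem for 4--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geography of a finitely presented group $G$ records the signatures and Euler characteristics of the closed oriented 4--manifolds with fundamental group $G$. We determine exactly which subsets of $\zz^2$ are geographies. We then prove that no algorithm computes the geography, or even the Hausmann--Weinberger invariant, of a right-angled Artin group from its defining graph. In particular, Hildum's conjectured formula for this invariant is false. The results hold in both the smooth and the topological category.
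\end{abstract}

\maketitle

\section{Introduction}

Every finitely presented group is the fundamental group of a closed oriented 4--manifold, but the group limits how small such a manifold can be. This article answers two questions about the restrictions that a group places on the Euler characteristic $\chi$ and the signature $\sigma$: which restrictions can occur, and whether they can be computed.

Hausmann and Weinberger~\cite{hw} introduced $q(G)$, the least Euler characteristic of a closed oriented 4--manifold with fundamental group $G$; see also Problem 4.59 of Kirby's list~\cite{ki}. Kotschick~\cite{ko} studied the least value $p(G)$ of $\chi-\sigma$. Kirk and Livingston computed $q(\zz^n)$ in~\cite{kl1}, and in~\cite{kl2} they placed both invariants within the problem of finding all pairs $(\sigma,\chi)$ for a given group. Later work treats finite groups~\cite{ah} and 3--manifold groups~\cite{sw}. Miller Eismeier~\cite{me} recently showed that the smooth and topological versions of $q$ can differ.

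Problem 3 of~\cite{kl2} asks for classes of groups whose geography can be found algorithmically. For arbitrary presentations one expects the word problem to stand in the way, as it does for the deficiency and the second homology~\cite{go}. The natural class to consider after free and free abelian groups is that of the right-angled Artin groups $A_\Gamma$. Such a group has one generator for each vertex of a finite graph $\Gamma$, and two generators are made to commute when they are joined by an edge. Its word problem is easy, and its deficiency and cohomology ring can be read from $\Gamma$. Hildum~\cite{hi} computed $q(A_\Gamma)$ for several infinite families of graphs and conjectured a formula for all of them.

\medskip
\noindent{\bf Summary of main results.}

Groups are finitely presented, and 4--manifolds are closed, connected and oriented unless we say otherwise. All the manifolds we construct are smooth, and our lower bounds use only Poincar\'e duality. Each result therefore holds whether one works with smooth manifolds, topological manifolds or finite Poincar\'e complexes.

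\begin{definition}
The {\em geography} of $G$ is $\calg(G)=\{(\sigma(M),\chi(M)) \mid \pi_1(M)\cong G\}$. A nonempty set $S\subset\zz^2$ is {\em admissible} if the following hold.
\begin{enumerate}
\item $\chi\equiv\sigma \pmod 2$ for all $(\sigma,\chi)\in S$.
\item If $(\sigma,\chi)\in S$, then $(-\sigma,\chi)\in S$ and $(\sigma\pm1,\chi+1)\in S$.
\item $\chi-|\sigma|$ is bounded below on $S$.
\end{enumerate}
\end{definition}

Every geography is admissible~\cite[Section 3]{kl2}. Theorem~\ref{universal} shows that there is no other general restriction.

\medskip
\noindent{\bf Theorem.} {\em A subset of $\zz^2$ is the geography of a finitely presented group if and only if it is admissible. The group can be chosen to have a finite 4--dimensional Eilenberg-MacLane space.}
\medskip

For instance, any two integers $p\le q$ with $p$ even are the invariants $p(G)$ and $q(G)$ of some group.

Write $h(G)$ for the least second Betti number of a 4--manifold with fundamental group $G$. If $\Gamma$ has vertex set $V$ and edge set $E$, then
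$$q(A_\Gamma)=2-2|V|+h(A_\Gamma),\qquad |E|\le h(A_\Gamma)\le 2|E|.$$
Our main result is Theorem~\ref{main}.

\medskip
\noindent{\bf Theorem.} {\em From a polynomial with integer coefficients one can compute a finite graph $\Gamma$ without 5--cliques such that $h(A_\Gamma)=|E|$ if and only if the polynomial has an integer zero. Hence no algorithm computes the Hausmann--Weinberger invariant of a right-angled Artin group from its graph, even among groups of cohomological dimension four.}
\medskip

The dimension cannot be lowered. If $\Gamma$ has no 4--clique, then $h(A_\Gamma)=2|E|$, and the whole geography is known~\cite{kl2,hi}.

Hildum's conjecture~\cite[Conjecture 1.3]{hi} states that $h(A_\Gamma)=2|E|-m_2(A_\Gamma)$, where $m_2$ is the largest rank of a form $(x,y)\mapsto\langle x\cup y,\alpha\rangle$ on $H^2(A_\Gamma;\zz/2)$ with $\alpha\in H_4(A_\Gamma;\zz/2)$. The right side is computable, so the conjecture is false, and no computable correction can repair it. Proposition~\ref{hildum} gives an explicit counterexample with 20 vertices.

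Here is the idea of the proof. If $h(A_\Gamma)=|E|$, then some class in $H_4(A_\Gamma)$ defines a unimodular form on $H^2(A_\Gamma)$. This is a Diophantine condition with one unknown for each 4--clique. There are two difficulties. The first is that each unknown occurs in only three entries above the diagonal, so one needs a way to copy it. We use odd cycles to produce factors $4d^2\pm m^2$ of the determinant, and such a factor is a unit only if $d=0$. The second is that a solution must be turned into a manifold whose fundamental group is exactly $A_\Gamma$, without adding to the second homology. For this we use products of a circle with 3--manifolds whose relations can be unwound one at a time.

The lower bounds of Section~\ref{secnot} and the substitution construction of Lemma~\ref{subst} go back to~\cite{kl1,kl2}; see also~\cite{hi}. The 3--manifolds are a variant of Sullivan's~\cite{su}, and expressing polynomials as determinants through sums over paths follows Valiant~\cite{va}. Earlier applications of Hilbert's tenth problem to topology include~\cite{ck,mw}.

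Section~\ref{secreal} proves the first theorem. Sections~\ref{secex}, \ref{secraag} and~\ref{secdio} prove the second and do not depend on Section~\ref{secreal}. Section~\ref{secprob} lists some open problems.

\section{Notation and Basic Results}\label{secnot}

We write $\beta_i$ for rational Betti numbers, and $b^+$ and $b^-$ for the positive and negative indices of a real symmetric form, or of the intersection form of a 4--manifold. Thus
\begin{equation}\label{coords}
\tfrac12\big(\chi(M)\pm\sigma(M)\big)=b^\pm(M)+1-\beta_1(M).
\end{equation}

\subsection{Lower bounds}
A class $\alpha\in H_4(G)$ defines a form $\phi_\alpha(x,y)=\langle x\cup y,\alpha\rangle$ on $H^2(G)$, and on $H^2(G;\ff)$ for every field $\ff$. Let $\nu_\ff(\alpha)$ be its nullity over $\ff$.

\begin{lemma}\label{lower}
Let $\pi_1(M)=G$ and let $\alpha\in H_4(G)$ be the image of $[M]$. Then
\begin{enumerate}
\item $\dim H^2(M;\ff)\ge\dim H^2(G;\ff)+\nu_\ff(\alpha)$ for every field $\ff$;
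\item $b^\pm(M)\ge\beta_2(G)-b^\mp(\phi_\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $K(G,1)$ is obtained from $M$ by attaching cells of dimension at least three. So $H^2(G;\ff)$ embeds in $H^2(M;\ff)$, and the intersection form restricts to $\phi_\alpha$. The radical of a subspace lies in its orthogonal complement, which gives (1). The space $H^2(G;\rr)$ contains a positive semidefinite subspace of dimension $\beta_2(G)-b^-(\phi_\alpha)$, and this meets a maximal negative definite subspace of $H^2(M;\rr)$ trivially. This gives (2) for one sign, and the other sign is symmetric.
\end{proof}

\subsection{Surgery on circles}
Connected sum with $S^1\times S^3$ adds a free generator to $\pi_1$ and does not change $b^\pm$. Surgery on a circle adds a relation, preserves $\sigma$, and raises $\chi$ by 2. By (\ref{coords}), it preserves $b^\pm$ if the circle has infinite order in homology, and it raises both $b^+$ and $b^-$ by one if the circle is null-homologous.

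A {\em block} is a smooth 4--manifold $X$ together with a presentation of $\pi_1(X)$ on exactly $\beta_1(X)$ generators. A product of two closed orientable surfaces, with its standard presentation, is a block.

\begin{lemma}\label{subst}
Let $X_1,\ldots,X_n$ be blocks and $V$ a finite set. Assign a word in $V$ to each generator of each block. Then there is a smooth 4--manifold $M$ with $\beta_2(M)=\sum\beta_2(X_i)$ whose fundamental group has generators $V$ and has as relators those of the blocks, with each generator replaced by its word.
\end{lemma}

\begin{proof}
Form the connected sum of the $X_i$ and $|V|$ copies of $S^1\times S^3$. For each generator $g$ of a block, with word $w$, perform surgery on a circle representing $g^{-1}w$. These circles are linearly independent in rational homology.
\end{proof}

\begin{lemma}\label{sphere}
Let $T$ and $T'$ be disjoint tori in a smooth 4--manifold, with self-intersections $\tau$ and $0$. Join them by an arc, and use it to give a common base point to bases $f,g$ of $\pi_1(T)$ and $f',g'$ of $\pi_1(T')$. Then surgery on circles representing $f^{-1}f'$ and $g^{-1}g'$ can be performed so that the result contains an embedded sphere of self-intersection $\tau$. The construction takes place near the tori and the arc.
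\end{lemma}

\begin{proof}
Orient the tori so that the correspondence of bases reverses orientation, and tube them together along the arc. The resulting surface has self-intersection $\tau$. It is the double of a punctured torus, with the two bases corresponding. Two disjoint arcs representing the basis cut the punctured torus into a disk, and their doubles are disjoint circles representing the required classes. Each circle has a neighborhood pair $(S^1\times D^3,S^1\times D^1)$, which we replace by $(D^2\times S^2,D^2\times S^0)$. The surface becomes a sphere. Its normal Euler number is unchanged, being an invariant of oriented cobordism of pairs.
\end{proof}

\subsection{The cohomology of $A_\Gamma$}
The ring $H^*(A_\Gamma)$ is the exterior algebra on the vertices of $\Gamma$ modulo the products of non-adjacent vertices~\cite{cd}. So the edges form a basis of $H^2(A_\Gamma)$, and a class $\alpha\in H_4(A_\Gamma)$ is an arbitrary choice of an integer $\alpha_K$ for each oriented 4--clique $K$. Call two edges {\em opposite} if their four endpoints form a 4--clique $K$. The matrix of $\phi_\alpha$ has entry $\pm\alpha_K$ at such a pair, and all its other entries are zero.

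\begin{lemma}\label{unimod}
If $\pi_1(M)=A_\Gamma$, then $\beta_2(M)\ge|E(\Gamma)|$. If equality holds, then $\phi_\alpha$ is unimodular, where $\alpha$ is the image of $[M]$.
\end{lemma}

\begin{proof}
As $H_1(M)$ is torsion-free, $\dim H^2(M;\ff)=\beta_2(M)$ for every $\ff$. Apply Lemma~\ref{lower}(1) to every prime field.
\end{proof}

\section{Realizing Geographies}\label{secreal}

\begin{theorem}\label{universal}
Every admissible set $S$ is the geography of a group with a finite 4--dimensional Eilenberg-MacLane space.
\end{theorem}

Use the coordinates $a^\pm=(\chi\pm\sigma)/2$. In these coordinates $S$ is a nonempty subset of $\zz^2$ that is bounded below, symmetric under exchange of coordinates, and closed under increasing either coordinate. Let $S_0$ be the translate of $S$ along the diagonal in which the smallest coordinate is $0$. It has finitely many minimal points $(a_i^+,a_i^-)$, $1\le i\le m$. Let $D$ be the largest coordinate of a minimal point. Then $(0,D)$ and $(D,0)$ lie in $S_0$, so
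\begin{equation}\label{far}
(a^+,a^-)\in S_0\quad\text{whenever } a^+,a^-\ge0 \text{ and } a^++a^-\ge2D.
\end{equation}
We build a group with one class in $H_4$ for each minimal point, and arrange that any other class is too expensive to matter.

\subsection{The group}
Let $e_1,\ldots,e_m$ be the standard basis of $\zz^m$. We choose a finite set of {\em handles}. Each handle $j$ carries a linear form $\ell_j\co\zz^m\to\zz$, and a {\em glued} handle also carries a number $\tau_j\in\{0,\pm1\}$. There are three kinds.
\begin{enumerate}
\item For each sign and each $1\le d\le D$, there is a glued handle with $\tau_j=\pm1$. It has $\ell_j(e_i)=0$ if $d\le a_i^\pm$, and $\ell_j(e_i)=1$ otherwise.
\item For each $i$, there is a glued handle with $\tau_j=0$ and $\ell_j(c)=c_i$. This makes $g=2D+m$ glued handles in all.
\item For each of the $m+1$ forms $\sum_l c_l$ and $\sum_l c_l-2c_i$, $1\le i\le m$, there are $m+g$ {\em free} handles carrying that form. Let $k$ be the number of free handles.
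\end{enumerate}
The forms in (3) all take values $\pm1$ at $c$ if and only if $c=\pm e_i$ for some $i$. Indeed, that condition forces each $c_i$ to be $0$ or $\sum_l c_l$.

Let $P$ be the 2--complex of the presentation with generators $x_j,y_j$ for all handles $j$, and relators
$$R_i=\prod_j[x_j,y_j]^{\ell_j(e_i)},\qquad 1\le i\le m,$$
where the handles of the second kind are written last. Up to homotopy, $P$ is a wedge of circles with $m$ punctured tori attached along essential loops, so it is aspherical. We have $H_2(P)=\zz^m$, and $\langle x_j^*\cup y_j^*,c\rangle=\ell_j(c)$. All other products of the dual basis vanish, apart from those given by skew symmetry. Let $s,t$ generate $\pi_1(T^2)$.

Next take a boundary connected sum $X$ of oriented disk bundles over tori. For each glued handle include two bundles, whose zero sections $F_j$ and $F_j'$ have self-intersections $\tau_j$ and $0$. Include enough further bundles that $\beta_2(X)\ge m+4g$. The compact manifold $X$ is aspherical. Davis's reflection trick (\cite{da1}, \cite[Section 11.1]{da2}) embeds $X$ as a retract of a closed, smooth, oriented, aspherical 4--manifold $N$, on which the reflections act by reversing orientation. Thus $b^+(N)=b^-(N)$; call this number $n_0$. Because of the retraction, each of the tori is $\pi_1$--injective in $N$, and the direct sum of their first homology groups is a direct summand of $H_1(N)$.

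Join $N$ to $P\times T^2$ by an arc. For each glued handle attach two copies of $T^2\times[0,1]$, one joining $F_j$ to the torus $x_j\times s$ and one joining $F_j'$ to $y_j\times s$. The result is a graph of aspherical spaces with $\pi_1$--injective attaching maps. It is therefore a finite 4--dimensional $K(G_0,1)$ for its fundamental group $G_0$. Set
$$K=n_0+m+2k+2g-D.$$

\subsection{Building manifolds}

\begin{prop}\label{build}
For each $i$ there is a smooth 4--manifold with fundamental group $G_0$ and $b^\pm=K+a_i^\pm$.
\end{prop}

\begin{proof}
Say that $j$ is {\em on} if $\ell_j(e_i)\ne0$, and {\em off} otherwise. All free handles are on. Let $\Sigma$ be the closed surface whose group is generated by the $x_j,y_j$ with $j$ on, subject to $R_i$. Take the connected sum of $\Sigma\times T^2$, $N$, and copies of $S^1\times S^3$. The last provide the generators $x_j,y_j$ with $j$ off and the $2g$ stable letters of the graph of spaces.

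Perform surgery on the $m-1$ relators $R_l$ with $l\ne i$, and on $[x_j,t]$ and $[y_j,t]$ for each $j$ that is off. All these circles are null-homologous. The surface $\Sigma\times T^2$ contributed $1$ to $b^\pm$ along with $2$ for each handle that is on, so now
$$b^\pm=n_0+1+(m-1)+2(k+g)=K+D.$$
Next perform the $4g$ surgeries that identify $x_j,s$ and $y_j,s$ with bases of $\pi_1(F_j)$ and $\pi_1(F_j')$, conjugated by the stable letters. These circles have independent images in $H_1(N;\qq)$, so $b^\pm$ is unchanged. The relations $[x_j,s]=[y_j,s]=1$ for $j$ off follow from the identifications. Hence the fundamental group is $G_0$.

For $j$ on, the tori $x_j\times s$ are disjointly embedded in $\Sigma\times T^2$ with self-intersection $0$. By Lemma~\ref{sphere}, the identifications can be made so as to produce disjoint spheres of self-intersection $\tau_j$, one for each glued handle that is on. There are $D-a_i^\pm$ of self-intersection $\pm1$. Blowing these down preserves $\pi_1$ and gives $b^\pm=K+a_i^\pm$.
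\end{proof}

\subsection{Lower bounds}

\begin{prop}\label{exclude}
If $\pi_1(M)=G_0$, then $(b^+(M)-K,\,b^-(M)-K)\in S_0$.
\end{prop}

\begin{proof}
By the Mayer--Vietoris sequence, $H_4(G_0)=\zz[N]\oplus H_2(P)$, so we may write the image of $[M]$ as $\alpha=(n,c)$. Over any field $\ff$, the group $H^1(N)$ maps onto the first cohomology of the $2g$ tori. It follows that $H^2(G_0)$ is the subspace $W$ of
$$H^2(N)\oplus H^2(P\times T^2)$$
on which the $2g$ independent functionals $[F_j]-[x_j\times s]$ and $[F_j']-[y_j\times s]$ vanish. The form $\phi_\alpha$ is the restriction to $W$ of an ambient form, which is the orthogonal sum of the following.
\begin{itemize}
\item On $H^2(N)$, it is $n$ times the intersection form.
\item On $H^2(P)\oplus H^2(T^2)$, it is a hyperbolic plane plus a radical, provided that $c$ is nonzero over $\ff$.
\item On $V_j=\langle x_j^*s^*,x_j^*t^*,y_j^*s^*,y_j^*t^*\rangle$, it is $\ell_j(c)$ times a sum of two hyperbolic planes.
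\end{itemize}
In particular,
\begin{equation}\label{b2}
\beta_2(G_0)=2n_0+m+1+4k+2g.
\end{equation}
The same sequence shows that $\dim H^2(G_0;\ff)-2\dim H^1(G_0;\ff)$ is independent of $\ff$, since the corresponding number for $N$ is $\chi(N)-2$. Computing $\chi(M)$ over $\ff$ and using Lemma~\ref{lower}(1), we obtain
\begin{equation}\label{modp}
\beta_2(M)\ge\beta_2(G_0)+\nu_\ff(\alpha).
\end{equation}

We now work over $\rr$, allow $n$ and $c$ to be real, and suppose that $n>0$ and $c\ne0$. Say that $j$ is on if $\ell_j(c)\ne0$. Let $\overline V$ be the ambient space modulo its radical. Then
$$b^\pm(\overline V)=n_0+1+2\,\#\{j\text{ on}\}.$$
The two equations of a glued handle that is off can be satisfied by adjusting the component in $V_j$, which lies in the radical. So the image of $W$ in $\overline V$ is $Z^\perp$, where $Z$ is spanned by the vectors dual to the functionals of the glued handles that are on. The components of these vectors in $V_j$ are nonzero multiples of $y_j^*t^*$ and $x_j^*t^*$. Hence the vectors are independent and mutually orthogonal, with squares $\tau_j/n$ and $0$. From $b^\mp(Z^\perp)=b^\mp(\overline V)-\dim Z+b^\pm(Z)$ we get
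$$b^\mp(\phi_\alpha)=n_0+1+2\,\#\{j\text{ free and on}\}+\#\{j\text{ glued and on},\ \tau_j=\pm1\}.$$
Together with (\ref{b2}), this gives
\begin{equation}\label{real}
\beta_2(G_0)-b^\mp(\phi_\alpha)\ge K+\#\{j\text{ glued and off},\ \tau_j=\pm1\}.
\end{equation}
Replacing $\alpha$ by $-\alpha$ exchanges $b^+(\phi_\alpha)$ and $b^-(\phi_\alpha)$. So the left side of (\ref{real}) is at least $K$ on a dense set of real classes. Since the indices of a form are lower semicontinuous, it is at least $K$ for every class. By Lemma~\ref{lower}(2), $b^\pm(M)\ge K$.

If $n=1$ and $c=\pm e_i$, then (\ref{real}) gives $b^\pm(M)\ge K+a_i^\pm$ and we are done. If $n=-1$ and $c=\pm e_i$, we are done by the symmetry of $S_0$.

In every other case some prime $p$ divides either $n$ or one of the forms in (3) evaluated at $c$. The ambient form then has nullity at least $m+4g$ over $\zz/p$. Since $W$ has codimension $2g$, we have $\nu_{\zz/p}(\alpha)\ge m+2g$. By (\ref{b2}) and (\ref{modp}), $\beta_2(M)\ge2K+2D$, and (\ref{far}) applies.
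\end{proof}

\begin{proof}[Proof of Theorem~\ref{universal}]
By the two propositions, connected sums with $\pm\cc P^2$, and (\ref{coords}), the geography of $G_0$ is a diagonal translate of $S$. It remains to correct the translation.

Let $\Theta$ be a triangle-free graph with $v$ vertices and $e$ edges, and let $G=G_0*A_\Theta$. Then $H_4(G)=H_4(G_0)$, the number $\beta_1$ increases by $v$, and over every field each $\phi_\alpha$ acquires a zero summand of rank $e$. So Proposition~\ref{exclude} holds for $G$ with $K+e$ in place of $K$, by the same proof. So does Proposition~\ref{build}: add $v$ copies of $S^1\times S^3$ and perform surgery on $e$ commutators. Hence $\calg(G)$ is the translate of $\calg(G_0)$ by $(e-v,e-v)$. Disjoint unions of points and complete bipartite graphs $K_{3,3}$ realize every integer value of $e-v$.
\end{proof}

\section{Basic Examples}\label{secex}

We will use two ways of enlarging a graph along an edge $e$.

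\begin{definition}
To attach a {\em cap} along $e$, add two new vertices that form a 4--clique with the ends of $e$. To attach a {\em pentagon} along $e$, put $g_0=e$ and add five disjoint new edges $g_1,\ldots,g_5$ on ten new vertices. Then join both ends of $g_i$ to both ends of $g_j$ for
$$(i,j)=(0,1),\ (1,2),\ (2,3),\ (3,4),\ (4,5),\ (5,1).$$
The joining edges are called {\em cross edges}.
\end{definition}

Counting $e$, a cap has 6 edges and a pentagon has 30. A cap creates one new 4--clique. A pentagon creates six, one for each pair in the list.

\begin{lemma}\label{gadgetblock}
Let $\Pi$ be a cap or a pentagon, including the edge $e$. There is a block whose presentation is the standard one of $A_\Pi$ and whose second Betti number is $|E(\Pi)|$.
\end{lemma}

\begin{proof}
For a cap, take $T^4$. For a pentagon, apply Lemma~\ref{subst} to $T^2\times\Sigma_3$, $T^2\times\Sigma_2$ and $T^2\times\Sigma_1$, where $\Sigma_n$ is the surface of genus $n$. Send the generators of the first factors to the ends of $g_1$, $g_3$ and $g_4$. Send the standard pairs of generators of the second factors to the ends of $(g_0,g_2,g_5)$, $(g_2,g_4)$ and $(g_5)$. The relators are the commutators of the 24 cross edges, together with
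$$r_1,\quad r_0r_2r_5,\quad r_3,\quad r_2r_4,\quad r_4,\quad r_5,$$
where $r_i$ is the commutator of the ends of $g_i$. These six words normally generate the same subgroup as the $r_i$. The second Betti number is $14+10+6=30$.
\end{proof}

\begin{lemma}\label{gadgetdet}
Let $\Gamma$ be obtained from $\Gamma_0$ by attaching some caps and $n$ pentagons along distinct edges. Let $\alpha\in H_4(A_\Gamma)$, and let $\alpha_0$ be its restriction to the 4--cliques of $\Gamma_0$. If $\det\phi_\alpha\ne\pm1$ is excluded, that is, if $\phi_\alpha$ is unimodular, then $\alpha_K=\pm1$ for every new 4--clique $K$. Whenever these coefficients are all $\pm1$, we have
$$\det\phi_\alpha=\pm2^n\det\Phi.$$
Here $\Phi$ is obtained from the matrix of $\phi_{\alpha_0}$ by deleting the rows and columns of the capped edges, and placing $\frac12$ or $-\frac12$ on the diagonal at each edge carrying a pentagon.
\end{lemma}

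\begin{proof}
Suppose that an edge lies in just one 4--clique $K$. Its row and its column then contain the single entry $\pm\alpha_K$. So the determinant is $-\alpha_K^2$ times that of the matrix with this edge and its opposite edge deleted. This applies to the new edges of a cap and to the cross edges of a pentagon. It proves the first assertion, and it removes all the cross edges and all six edges of each cap.

In a pentagon, the submatrix on $g_1,\ldots,g_5$ is a signed adjacency matrix of a 5--cycle, and has determinant $\pm2$. Deleting $g_1$ leaves a signed path on four vertices, of determinant $1$. So the diagonal entry of the inverse at $g_1$ is $\pm\frac12$. The only entry joining this submatrix to the rest is the entry $\pm1$ between $g_1$ and $g_0$. Taking the Schur complement multiplies the determinant by $\pm2$ and places $\pm\frac12$ on the diagonal at $g_0$.
\end{proof}

\begin{prop}\label{hildum}
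There is a graph $\Gamma$ with 20 vertices and 54 edges for which $2|E|-m_2(A_\Gamma)=54$ but $h(A_\Gamma)\ge55$.
\end{prop}

\begin{proof}
Let $\Gamma_0$ be the subgraph of a pentagon spanned by $g_1,\ldots,g_5$, and obtain $\Gamma$ by attaching a new pentagon along $g_1$. Each of the eleven 4--cliques of $\Gamma$ contains a cross edge that lies in no other. So $\phi_\alpha$ can be unimodular only if all eleven coefficients are $\pm1$. In that case Lemma~\ref{gadgetdet} gives $|\det\phi_\alpha|=2\,|2\pm\frac12|$, which is $3$ or $5$. This is odd, so $m_2(A_\Gamma)=54$. It is not $1$, so $h(A_\Gamma)\ge55$ by Lemma~\ref{unimod}.
\end{proof}

\section{Right-Angled Artin Groups}\label{secraag}

In this section we convert certain systems of determinantal equations into graphs.

\begin{definition}
A {\em word system} consists of the following finite data.
\begin{enumerate}
\item A triangle-free graph $\Delta$ with vertex set $U$.
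\item A set of {\em columns}. Each column $j$ specifies three distinct, pairwise non-adjacent vertices $u_j,u_j',u_j''\in U$.
\item A set of {\em constraints}. Each constraint $k$ specifies a set $I_k\subset U$ and a set $J_k$ of columns with $|I_k|=|J_k|$. Every column must lie in $J_k$ for at least four constraints $k$.
\end{enumerate}
An {\em assignment} is a choice of integers $x_j,y_j$ for each column. It determines elements
$$w_j=u_j^{-1}(u_j')^{x_j}(u_j'')^{y_j}\in A_\Delta.$$
Let $Z_k\subset A_\Delta$ be the subgroup generated by $U\setminus I_k$ and the $w_j$ with $j\in J_k$. The assignment is a {\em strong solution} if $Z_k=A_\Delta$ for all $k$. It is a {\em weak solution} if every $Z_k$ maps onto $H_1(A_\Delta)=\zz^U$.
\end{definition}

Thus a weak solution is one for which, in the matrix with columns $[w_j]\in\zz^U$, each minor with rows $I_k$ and columns $J_k$ is $\pm1$.

\begin{theorem}\label{graph}
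From a word system one can compute a graph $\Gamma$ without 5--cliques that has the following properties.
\begin{enumerate}
\item If the system has a strong solution, then there is a smooth 4--manifold $M$ with $\pi_1(M)\cong A_\Gamma$ and $\beta_2(M)=|E(\Gamma)|$.
\item If $\phi_\alpha$ is unimodular for some $\alpha\in H_4(A_\Gamma)$, then the system has a weak solution.
\end{enumerate}
\end{theorem}

\subsection{A family of 3--manifolds}

\begin{lemma}\label{three}
Let $t_1,\ldots,t_n$ be a list of three-element sets with union $C$. There is a closed oriented 3--manifold $Y$ with a presentation
$$\pi_1(Y)=\langle\, C\mid\lambda_c,\ c\in C\,\rangle$$
such that, for every group $Q$ and every function $f\co C\to Q$, the following are equivalent.
\begin{enumerate}
\item[(a)] For each $i$, the elements of $f(t_i)$ commute.
\item[(b)] We have $f(\lambda_c)=1$ for all $c$. Moreover, $f(d)$ and $f(e)$ commute whenever $t_i=\{c,d,e\}$ and $c$ also occurs in a later triple.
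\end{enumerate}
In particular $\beta_1(Y)=|C|$, and $S^1\times Y$ is a block with $\beta_2=2|C|$.
\end{lemma}

\begin{proof}
Let $H$ be a ball $B$ with a 1--handle attached for each $c\in C$, so that $\pi_1(H)$ is free on $C$. Let $m_c\subset\partial H$ be the belt circle of the handle $c$. Let $H_i$ be the union of $B$ and the three handles in $t_i$. Choose a disk in $\partial B$ that contains the six feet of these handles and misses the other feet. It determines a surface $\Sigma_i\subset\partial H$ of genus three with one boundary circle, which is also the complement of a disk in $\partial H_i$.

Identify $H_i$ with a neighborhood of the three coordinate circles in $T^3$. This is one side of a Heegaard splitting, and the three coordinate tori meet the other side in a complete system of meridian disks. Call their boundaries $\gamma_{i,c}$, $c\in t_i$, and isotope them into $\Sigma_i$. If $t_i=\{c,d,e\}$, the curve $\gamma_{i,c}$ represents a conjugate of $[d,e]^{\pm1}$ in $\pi_1(H_i)$. It bounds a punctured torus in $H_i$ that has, up to sign, the same intersection numbers with the coordinate circles as the cocore of the handle $c$. So it can be oriented to be homologous to $m_c$ in $\partial H_i$.

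Both systems of curves cut $\Sigma_i$ into a connected planar surface. There is therefore an orientation-preserving homeomorphism $\psi_i$ of $\Sigma_i$, fixed on the boundary, that takes each oriented $m_c$ to $\gamma_{i,c}$. It preserves intersection numbers with the classes $[m_c]$, so it does not change the map $H_1(\Sigma_i)\to H_1(H_i)$. Extend it over $\partial H$ by the identity, and put $\psi=\psi_1\circ\cdots\circ\psi_n$. Let $Y$ be given by the Heegaard diagram with curves $\psi(m_c)$ on $H$, and let $\lambda_c$ be a word representing $\psi(m_c)$.

A function $f$ defines a map $H\to K(Q,1)$ that is constant on $B$. Let $\rho$ be its restriction to $\partial H$. Suppose that the elements of $f(t_i)$ commute. The homomorphism that $\rho$ induces on $\pi_1(\Sigma_i/\partial\Sigma_i)$ then factors through $H_1(H_i)$, so it is unchanged by $\psi_i$. Hence $\rho\circ\psi_i$ and $\rho$ are homotopic on $\Sigma_i$ relative to the boundary, and $\rho\circ\psi_i\simeq\rho$.

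Now let $t_i=\{c,d,e\}$ be the last triple containing $c$. The later homeomorphisms fix $m_c$, so $\psi(m_c)=\psi_1\cdots\psi_{i-1}(\gamma_{i,c})$. We conclude that if each of $f(t_1),\ldots,f(t_{i-1})$ consists of commuting elements, then $f(\lambda_c)$ is conjugate to $[f(d),f(e)]^{\pm1}$. This shows at once that (a) implies (b), and it shows by induction on $i$ that (b) implies (a). Taking $Q=\zz^C$ shows that each $\lambda_c$ lies in the commutator subgroup, which gives the last assertion.
\end{proof}

\subsection{The graph}
Fix a word system. Let $j$ be a column, and let $k_1,\ldots,k_r$ be the constraints with $j\in J_k$, so that $r=r_j\ge4$. Introduce new vertices $a_i,b_i,c_i,d_i$ for $i\in\zz/r$, called the {\em links} of $j$. Different columns have different links. The {\em triples of $j$} are, in this order,
\begin{align*}
&\{k_i,c_i,d_i\},&&i=1,\ldots,r,\\
&\{c_i,a_i,a_{i+1}\},&&i=1,\ldots,r,\\
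&\{d_i,b_i,b_{i+1}\},&&i=1,\ldots,r.
\end{align*}
Their union $C_j$ has $5r$ elements. Each $k_i$ lies in one triple of $j$. Each link $v$ lies in two, an earlier one $t_v^-$ and a later one $t_v^+$. We say that the links $a_i$ and $c_i$ {\em test} $u_j'$, and that $b_i$ and $d_i$ {\em test} $u_j''$.

Let $\Lambda$ be the graph whose vertices are the constraints and the links, with two vertices adjacent when they lie in a common triple. Each edge of $\Lambda$ lies in exactly one triple. The triples are also the only triangles of $\Lambda$. Indeed, no two constraints are adjacent, and since $r\ge4$, the four neighbors of a link span only the two edges that come from its triples.

Form $\Gamma_0$ from the disjoint union of $\Delta$ and $\Lambda$ by joining each constraint to every vertex of $U$, and each link of $j$ to $u_j$, $u_j'$ and $u_j''$. A 4--clique of $\Gamma_0$ cannot lie in $\Lambda$, and it cannot have three vertices in $\Delta$. Nor can it have two vertices in each, because every edge of $\Lambda$ contains a link, and the neighbors of a link in $\Delta$ are pairwise non-adjacent. So the 4--cliques of $\Gamma_0$ are the sets
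\begin{equation}\label{cliques}
\{u\}\cup t,\qquad t\text{ a triple of }j,\quad u\in\{u_j,u_j',u_j''\}.
\end{equation}

Finally, obtain $\Gamma$ from $\Gamma_0$ as follows.
\begin{itemize}
\item Attach a cap along each edge of $\Delta$.
\item For each constraint $k$, attach a cap along each edge $\{u,k\}$ with $u\notin I_k$.
\item For each link $v$ of $j$, attach a pentagon along $\{u,v\}$, where $u$ is the vertex that $v$ tests. Attach a cap along the edge from $v$ to the other one of $u_j',u_j''$. Attach a pentagon along $t_v^-\setminus\{v\}$.
\end{itemize}
These edges are all distinct, and $\Gamma$ has no 5--clique.

Call the remaining edges of $\Gamma_0$ {\em bare}. For a constraint $k$, they are the $|I_k|$ edges $\{u,k\}$ with $u\in I_k$ and the $|J_k|$ edges $t\setminus\{k\}$ with $k\in t$. For a link $v$ of $j$, they are $\{u_j,v\}$ and $t_v^+\setminus\{v\}$. The number of bare edges is therefore
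\begin{equation}\label{bare}
\sum_j(2r_j+8r_j)=\sum_j2|C_j|.
\end{equation}

\subsection{From solutions to manifolds}

\begin{proof}[Proof of Theorem~\ref{graph}(1)]
Let $Y_j$ be the 3--manifold given by Lemma~\ref{three} for the list of triples of $j$. Apply Lemma~\ref{subst}, with $V$ the vertex set of $\Gamma$, to the blocks $S^1\times Y_j$ and to the blocks of Lemma~\ref{gadgetblock} for all the caps and pentagons. Assign the word $w_j$ to the circle factor of $S^1\times Y_j$, and assign to every other generator the vertex that it names. By (\ref{bare}), the resulting manifold $M$ has $\beta_2(M)=|E(\Gamma)|$.

All the relators of $\pi_1(M)$ hold in $A_\Gamma$. For the caps and pentagons this is clear. The word $w_j$ commutes with $C_j$, because every vertex of $C_j$ is adjacent to $u_j$, $u_j'$ and $u_j''$. The relators of $Y_j$ hold because (a) implies (b) in Lemma~\ref{three}.

Conversely, we check that adjacent vertices of $\Gamma$ commute in $\pi_1(M)$. This holds for every edge of a cap or a pentagon, including the edges along which they are attached. In particular it holds for the edges of $\Delta$, so there is a homomorphism $A_\Delta\to\pi_1(M)$. It also holds for the edges $t_v^-\setminus\{v\}$. So condition (b) of Lemma~\ref{three} is satisfied for each column, and (a) gives all the edges of $\Lambda$.

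A link of $j$ commutes with $w_j$, $u_j'$ and $u_j''$, and hence with $u_j$. A constraint $k$ commutes with $w_j$ for $j\in J_k$ and with each $u\notin I_k$. So it commutes with the image of $Z_k$, and $Z_k=A_\Delta$ because the solution is strong. This accounts for all the edges, and $\pi_1(M)\cong A_\Gamma$.
\end{proof}

\subsection{From unimodular forms to solutions}

\begin{proof}[Proof of Theorem~\ref{graph}(2)]
Suppose that $\phi_\alpha$ is unimodular. Fix an ordering of each triple $t$. Let $z_t\in\zz^U$ be the vector whose coordinate $z_t(u)$ is the coefficient of $\alpha$ on the ordered clique $(u,t)$, or zero if this is not a clique. If $t$ is a triple of $j$, then $z_t$ is supported on $u_j,u_j',u_j''$.

By (\ref{cliques}), each pair of opposite edges in $\Gamma_0$ has the form $\{u,v\}$, $t\setminus\{v\}$ with $v\in t$. The corresponding entry of the form is $\pm z_t(u)$, with a sign that depends only on $t$ and $v$. An edge of $\Lambda$ is $t\setminus\{v\}$ for exactly one pair $(t,v)$. So the matrix $\Phi$ of Lemma~\ref{gadgetdet} is a direct sum of matrices $\Phi_v$, one for each vertex $v$ of $\Lambda$.

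For a constraint $k$, we have $\det\Phi_k=\pm(\det B_k)^2$. Here $B_k$ is the square matrix with rows indexed by $I_k$ whose columns are the restrictions of the vectors $\pm z_t$ with $k\in t$.

Let $v$ be a link of $j$ that tests $u$. Order the four edges as $\{u_j,v\}$, $\{u,v\}$, $t_v^+\setminus\{v\}$, $t_v^-\setminus\{v\}$. Then
$$\Phi_v=\begin{pmatrix}0&0&m_+&m_-\\0&\delta&n_+&n_-\\m_+&n_+&0&0\\m_-&n_-&0&\delta'\end{pmatrix},\qquad\delta,\delta'\in\{\pm\tfrac12\},$$
where $(m_+,n_+)$ and $(m_-,n_-)$ are, each up to an overall sign, the coordinates at $(u_j,u)$ of $z_{t_v^+}$ and $z_{t_v^-}$. Hence
$$4\det\Phi_v=4(m_+n_--m_-n_+)^2\pm m_+^2.$$

There are two pentagons for each link. So Lemma~\ref{gadgetdet} expresses $\pm1$ as the product of the integers $\det\Phi_k$ and $4\det\Phi_v$, and each of these integers must be $\pm1$. The only integer solutions of $4d^2\pm m^2=\pm1$ have $d=0$ and $m=\pm1$. Thus $\det B_k=\pm1$ for each constraint, and at each link
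\begin{equation}\label{copy}
m_+=\pm1,\qquad m_+n_-=m_-n_+.
\end{equation}

Fix a column $j$. The triple $t=\{c_i,a_i,a_{i+1}\}$ is the later triple at $c_i$, so $z_t(u_j)=\pm1$. Hence $z_t(u_j')=-x\,z_t(u_j)$ for a unique integer $x$. By (\ref{copy}) at the links $a_i$, this integer does not depend on $i$; call it $x_j$. By (\ref{copy}) at $c_i$, we also have $z_t(u_j')=-x_jz_t(u_j)$ for $t=\{k_i,c_i,d_i\}$. In the same way, the links $b_i$ and $d_i$ give an integer $y_j$ with $z_t(u_j'')=-y_jz_t(u_j)$ for these same triples.

So for every triple $t$ of $j$ that contains a constraint, $z_t$ is an integer multiple of
$$-u_j+x_ju_j'+y_ju_j''=[w_j].$$
The minor of the vectors $[w_j]$ with rows $I_k$ and columns $J_k$ therefore divides $\det B_k=\pm1$. The integers $x_j,y_j$ form a weak solution.
\end{proof}

\section{Diophantine Equations}\label{secdio}

It remains to encode a polynomial equation as a word system for which weak and strong solvability agree.

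\subsection{Bilinear conditions}
Consider integer unknowns of three kinds, written $\xi$, $\eta$ and $\zeta$. A {\em bilinear condition} is a requirement of the form
\begin{equation}\label{bilinear}
\Big(\sum_{i\in A}\xi_i\Big)\Big(\sum_{i\in B}\eta_i\Big)+\sum_{i\in C}\zeta_i\in\{1,-1\},
\end{equation}
where the index sets may be empty.

\begin{lemma}\label{tobilinear}
From an integer polynomial one can compute a finite system of bilinear conditions that is solvable if and only if the polynomial has an integer zero.
\end{lemma}

\begin{proof}
By naming intermediate results, replace the polynomial equation by a system in unknowns $X_1,\ldots,X_n$ whose equations have the forms
$$X_i=1,\qquad X_i+X_j=X_l\ \ (i\ne j),\qquad X_iX_j=X_l.$$
Take unknowns $\xi_0,\ldots,\xi_n$, $\eta_0,\ldots,\eta_n$, $\zeta_1,\ldots,\zeta_n$, and three more unknowns $\epsilon_1,\epsilon_2,\epsilon_3$ of the kind $\zeta$. Require that each of
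$$\xi_0\eta_0,\qquad\epsilon_1,\qquad\epsilon_2,\qquad\epsilon_3,\qquad\epsilon_1+\epsilon_2+\epsilon_3$$
be $\pm1$. Then both signs occur among the $\epsilon_l$. So for any expression $F$ as on the left of (\ref{bilinear}) that does not involve the $\epsilon_l$, the three bilinear conditions $F+\epsilon_l\in\{1,-1\}$ together say that $F=0$.

In this way impose $\xi_i\eta_0+\zeta_i=0$ and $\xi_0\eta_i+\zeta_i=0$ for $1\le i\le n$. For the equations of the three forms above impose, respectively,
$$\xi_0\eta_0+\zeta_i=0,\qquad(\xi_i+\xi_j)\eta_0+\zeta_l=0,\qquad\xi_i\eta_j+\zeta_l=0.$$
Given a solution of these conditions, put $X_i=-\zeta_i\xi_0\eta_0$. Then $\xi_i=\xi_0X_i$ and $\eta_i=\eta_0X_i$, and the $X_i$ solve the original system. Conversely, given the $X_i$, take $\xi_0=\eta_0=1$, $\xi_i=\eta_i=-\zeta_i=X_i$, and $(\epsilon_1,\epsilon_2,\epsilon_3)=(1,1,-1)$.
\end{proof}

In the system just constructed, there are unknowns of all three kinds, and each unknown occurs in some condition.

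\subsection{Sums over paths}

\begin{lemma}\label{toword}
From the system of Lemma~\ref{tobilinear} one can compute a word system with the following properties. If the bilinear conditions are solvable, then the word system has a strong solution. If the word system has a weak solution, then the bilinear conditions are solvable.
\end{lemma}

\begin{proof}
The set $U$ contains two vertices for each unknown, its {\em chain vertex} and its {\em gate}, and three more vertices $t,\omega,z$. Arrange the chain vertices of the $\xi$ and $\zeta$ unknowns in a sequence starting at a vertex $s$. Arrange those of the $\eta$ unknowns in a second sequence starting at a vertex $\bar s$. There is one column $(u,u',u'')$ for each $u\in U\setminus\{\omega,z\}$, defined as follows.
\begin{itemize}
\item If $u$ is a chain vertex, then $u'$ is its gate. The vertex $u''$ is the next one in its sequence, or $z$ if there is none.
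\item If $u$ is the gate of a $\xi$ unknown, then $(u',u'')=(\bar s,z)$.
\item If $u$ is the gate of an $\eta$ or $\zeta$ unknown, then $(u',u'')=(t,z)$.
\item If $u=t$, then $(u',u'')=(\omega,z)$.
\end{itemize}
Let $\Delta$ be the graph in which $\omega$ is joined to all gates and chain vertices, and there are no other edges. It is triangle-free. The only column involving $\omega$ is $(t,\omega,z)$, so the three vertices of each column are pairwise non-adjacent.

Each bilinear condition gives a constraint $k$. Call a gate {\em open} if its unknown occurs in the condition, and {\em closed} otherwise. Let $J_k$ consist of all the columns except those of the closed gates, and let $U\setminus I_k$ consist of $s$, $z$ and the closed gates. Then $|I_k|=|J_k|$. List each constraint four times. This defines a word system.

Given an assignment, draw arcs $u\to u'$ and $u\to u''$ with weights $x_u$ and $y_u$. The resulting directed graph has no directed cycles. Fix a constraint $k$. Let $\rho(u)$ be the sum, over all directed paths from $u$ to $\omega$ that avoid the closed gates, of the product of the weights along the path. So $\rho(\omega)=1$, the function $\rho$ vanishes at $z$ and at the closed gates, and otherwise
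$$\rho(u)=x_u\rho(u')+y_u\rho(u'').$$
The quotient of $\zz^U$ by $z$, the closed gates, and the $[w_u]$ with $u\in J_k$ is infinite cyclic, generated by $\omega$, and $u$ maps to $\rho(u)\omega$. Hence $Z_k$ maps onto $\zz^U$ if and only if $\rho(s)=\pm1$.

Define $\xi_i$ to be the weight of the unique path from $s$ to $\bar s$ through the gate of $\xi_i$. Define $\eta_i$ and $\zeta_i$ similarly, using paths from $\bar s$ to $\omega$ and from $s$ to $\omega$. These integers do not depend on $k$, and $\rho(s)$ is the left side of (\ref{bilinear}). So a weak solution gives a solution of the bilinear conditions.

Conversely, suppose that the conditions have a solution. Give the arc from each chain vertex to its gate the value of the corresponding unknown. Give the arcs into $z$ weight $0$, and all other arcs weight $1$. Then $\rho(s)=\pm1$ for each constraint $k$. We show that $Z_k=A_\Delta$.

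Let $Z$ be the group of elements of $Z_k$ that commute with $\omega$. We claim that
\begin{equation}\label{coset}
u\in Z\,\omega^{\rho(u)}\quad\text{for every gate and every chain vertex }u.
\end{equation}
A closed gate lies in $Z$. If $u$ is an open gate with $u'=t$, then $\rho(u)=1$ and $w_uw_t=u^{-1}\omega\in Z$, so (\ref{coset}) holds. For the remaining vertices $u$, the word $w_u$ involves only gates and chain vertices, so it lies in $Z$. We have $u=(u')^{x_u}(u'')^{y_u}w_u^{-1}$, and $\omega$ centralizes $Z$. So (\ref{coset}) follows by induction, working backwards along the arcs.

Now $s\in Z$, and $s\in Z\omega^{\pm1}$ by (\ref{coset}). Hence $\omega\in Z$. By (\ref{coset}) again, $Z_k$ contains all the gates and chain vertices. It also contains $z$ and $t=\omega w_t^{-1}$. So the solution is strong.
\end{proof}

\subsection{Undecidability}

\begin{theorem}\label{main}
From a polynomial $f$ with integer coefficients one can compute a finite graph $\Gamma$ without 5--cliques for which the following are equivalent.
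\begin{enumerate}
\item The polynomial $f$ has an integer zero.
\item Some smooth 4--manifold $M$ has $\pi_1(M)\cong A_\Gamma$ and $\beta_2(M)=|E(\Gamma)|$.
\item Some topological 4--manifold or finite 4--dimensional Poincar\'e complex has these two properties.
\item The form $\phi_\alpha$ is unimodular for some $\alpha\in H_4(A_\Gamma)$.
\end{enumerate}
Consequently, in each of the three categories, no algorithm computes $q(A_\Gamma)$ from $\Gamma$, and none decides whether a given point lies in $\calg(A_\Gamma)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{tobilinear}, Lemma~\ref{toword} and Theorem~\ref{graph} in turn to obtain $\Gamma$. If (1) holds, the word system has a strong solution, and (2) follows. Clearly (2) implies (3), and (3) implies (4) by Lemma~\ref{unimod}. If (4) holds, the word system has a weak solution, and (1) follows.

Thus $f$ has an integer zero exactly when $q(A_\Gamma)=2-2|V|+|E|$. This happens exactly when $\calg(A_\Gamma)$ contains one of the finitely many points with $\chi=2-2|V|+|E|$ and $|\sigma|\le|E|$. By the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{ma}, no algorithm decides whether an integer polynomial has an integer zero.
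\end{proof}

\section{Problems}\label{secprob}

\begin{enumerate}
\item Theorem~\ref{main} separates $h(A_\Gamma)=|E|$ from $h(A_\Gamma)>|E|$. Can $q(A_\Gamma)$ be computed up to a bounded error? Is the error in Hildum's formula bounded?

\item Is Kotschick's invariant $p(A_\Gamma)$ computable? The bound in Lemma~\ref{lower}(2) depends only on real algebraic data, so the method used here does not apply directly.

\item Our proof relies on the search over $\alpha$. For a given class $\alpha\in H_4(A_\Gamma)$, can one compute the set $\calg(A_\Gamma,\alpha)$ of~\cite{kl2}? Which subsets of $\zz^2$ occur as $\calg(G,\alpha)$ for some group and class?

\item Which admissible sets are geographies of right-angled Artin groups?

\item The groups of Theorem~\ref{universal} have the same smooth and topological geography, and by~\cite{me} not all groups do. Which pairs of admissible sets occur as the smooth and topological geographies of a single group?
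\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ah} A.~Adem and I.~Hambleton, {\em Minimal Euler characteristics for even-dimensional manifolds with finite fundamental group}, Forum Math. Sigma 11 (2023).

\bibitem{ck} M.~\v{C}adek, M.~Kr\v{c}\'al, J.~Matou\v{s}ek, L.~Vok\v{r}\'{\i}nek and U.~Wagner, {\em Extendability of continuous maps is undecidable}, Discrete Comput. Geom. 51 (2014), 24--66.

\bibitem{cd} R.~Charney and M.~W.~Davis, {\em Finite $K(\pi,1)$s for Artin groups}, in Prospects in Topology, Ann. of Math. Stud. 138, Princeton Univ. Press, 1995, 110--124.

\bibitem{da1} M.~W.~Davis, {\em Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983), 293--324.

\bibitem{da2} M.~W.~Davis, {\em The Geometry and Topology of Coxeter Groups}, Princeton Univ. Press, 2008.

\bibitem{go} C.~McA.~Gordon, {\em Some embedding theorems and undecidability questions for groups}, in Combinatorial and Geometric Group Theory, London Math. Soc. Lecture Note Ser. 204, 1995, 105--110.

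\bibitem{hw} J.-C.~Hausmann and S.~Weinberger, {\em Caract\'eristiques d'Euler et groupes fondamentaux des vari\'et\'es de dimension 4}, Comment. Math. Helv. 60 (1985), 139--144.

\bibitem{hi} A.~Hildum, {\em The minimum $b_2$ problem for right-angled Artin groups}, Algebr. Geom. Topol. 15 (2015); arXiv:1401.2478.

\bibitem{ki} R.~Kirby (ed.), {\em Problems in low-dimensional topology}, in Geometric Topology, AMS/IP Stud. Adv. Math. 2.2, 1997.

\bibitem{kl1} P.~Kirk and C.~Livingston, {\em The Hausmann--Weinberger 4--manifold invariant of abelian groups}, Proc. Amer. Math. Soc. 133 (2005), 1537--1546.

\bibitem{kl2} P.~Kirk and C.~Livingston, {\em The geography problem for 4--manifolds with specified fundamental group}, Trans. Amer. Math. Soc. 361 (2009); arXiv:math/0608103.

\bibitem{ko} D.~Kotschick, {\em Four-manifold invariants of finitely presentable groups}, in Topology, Geometry and Field Theory, World Scientific, 1994, 89--99.

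\bibitem{mw} F.~Manin and S.~Weinberger, {\em Algorithmic aspects of immersibility and embeddability}, Int. Math. Res. Not. (2024).

\bibitem{ma} Yu.~Matiyasevich, {\em Hilbert's Tenth Problem}, MIT Press, 1993.

\bibitem{me} M.~Miller Eismeier, {\em The topological and smooth Hausmann--Weinberger invariants disagree}, arXiv:2601.07040.

\bibitem{su} D.~Sullivan, {\em On the intersection ring of compact three manifolds}, Topology 14 (1975), 275--277.

\bibitem{sw} H.~Sun and Z.~Wang, {\em Minimal Euler characteristics of 4--manifolds with 3--manifold groups}, Sci. China Math. 66 (2023), 2325--2336.

\bibitem{va} L.~G.~Valiant, {\em Completeness classes in algebra}, Proc. 11th ACM Symposium on Theory of Computing, 1979, 249--261.

\end{thebibliography}

\end{document}
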